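\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{neg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Cantor spectrum on $\Z^d$]{Cantor spectrum for quasi-periodic Schr\"odinger operators on $\Z^d$ with cosine type potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the operator $\eps\Delta+v(\theta+x\cdot\omega)$ on $\Z^d$, $d\ge2$, has Cantor spectrum for every Diophantine frequency and all but countably many small $\eps$, if the cosine type potential $v$ is either even and $C^2$, or real analytic. For analytic $v$ and almost every frequency, all gaps are open outside a countable set of $\eps$. We also show that, in contrast with dimension one, individual gaps can collapse. The proof continues a collapsed gap analytically in $\eps$ down to $\eps=0$.
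\end{abstract}
\maketitle

\section{Introduction}
Sinai's theorem \cite{Sin87} makes two assertions about one-dimensional quasi-periodic Schr\"odinger operators with a large cosine type potential: the eigenfunctions are localized, and the spectrum is a Cantor set. The first has been extended to $\Z^d$ \cite{Din97,CSZ23,CSZ24}. The known proofs of the second use a lower bound for the splitting of two resonant eigenvalues, and that bound has no analogue for $d\geq2$. Cao, Shi and Zhang \cite{CSZ24} designed their induction to tolerate collapsed gaps, and they did not expect gaps to open in general. We show that gaps on $\Z^d$ can indeed collapse, but that for even or analytic potentials the spectrum is still a Cantor set, apart from countably many couplings.

\subsection{Main result}
Let $d\ge2$, write $|x|=\sum_i|x_i|$, and consider
\begin{equation}\label{model}
H(\theta)=\eps\Delta+v(\theta+x\cdot\omega)\delta_{x,y},\qquad \Delta(x,y)=\delta_{|x-y|,1},
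\end{equation}
on $\ell^2(\Z^d)$, with $\theta\in\T=\R/\Z$. The frequency belongs to
$$\mathrm{DC}_{\tau,\gamma}=\{\omega\in\R^d:\ \|x\cdot\omega\|\ge\gamma|x|^{-\tau}\text{ for all }x\in\Z^d\setminus\{0\}\},$$
where $\|\cdot\|$ is the distance to $\Z$. We say that $v\in C^2(\T;\R)$ is of \emph{cosine type} if it has exactly two critical points and both are non-degenerate.

The spectrum $\Sigma$ of $H(\theta)$ does not depend on $\theta$. The integrated density of states (IDS)
$$\cN(E)=\int_\T\langle\delta_0,1_{(-\infty,E]}(H(\theta))\delta_0\rangle\,d\theta$$
is continuous \cite{DS84}, and $\Sigma$ is the support of $d\cN$. For $k\ne0$ let $y_k\in(0,1)$ be the fractional part of $k\cdot\omega$. The \emph{gap with label $k$} is the compact interval $\cG_k=\cN^{-1}(y_k)$. It is \emph{collapsed} if it is a point, and \emph{open} otherwise.

There is a unique $E_k$ for which $\{v\le E_k\}$ is an arc $[\theta_k,\theta_k+y_k]$. Put
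\begin{equation}\label{Gamma}
\Gamma_k=\sum_{x^0,\dots,x^{|k|}}\ \prod_{j=1}^{|k|-1}\frac1{E_k-v(\theta_k+x^j\cdot\omega)},
\end{equation}
where the sum is over the nearest neighbor paths of length $|k|$ from $0$ to $k$. No denominator vanishes. If $k$ lies on a coordinate axis there is only one path, so $\Gamma_k\neq0$.

\begin{thm}[Main Theorem]\label{main}
Let $v$ be of cosine type and $\omega\in\mathrm{DC}_{\tau,\gamma}$. Assume that $v$ is even, or that $v$ is real analytic. There is $\eps_0=\eps_0(v,d,\tau,\gamma)>0$ such that:
\begin{itemize}
\item[1.] If $\Gamma_k\ne0$, then $\cG_k$ is open for all but finitely many $\eps\in[0,\eps_0]$.
\item[2.] $\Sigma$ is a Cantor set for all but countably many $\eps\in[0,\eps_0]$.
\item[3.] If $v$ is real analytic and $\omega$ avoids a null set depending only on $v$, then for all but countably many $\eps\in[0,\eps_0]$ every gap $\cG_k$ is open.
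\end{itemize}
\end{thm}

Without symmetry or analyticity we obtain a generic statement.

\begin{thm}\label{generic}
Let $v_0$ be of cosine type and $\omega\in\mathrm{DC}_{\tau,\gamma}$. There are $\eps_0>0$ and a neighborhood $U$ of $v_0$ in $C^2(\T;\R)$ such that, for each $0<\eps<\eps_0$, $\Sigma$ is a Cantor set for all $v$ in a dense $G_\delta$ subset of $U$.
\end{thm}

For $d=1$ every gap is open at every small $\eps>0$ \cite{GWX25}. This fails for $d\geq2$, so the exceptional couplings in part 1 cannot be dropped.

\begin{thm}\label{collapse}
Let $\omega\in\mathrm{DC}_{\tau,\gamma}$ satisfy $0<-\omega_2<\omega_1<\frac14$. There is a segment $(v_s)_{0\le s\le1}$ of even real analytic cosine type potentials such that, for every sufficiently small $\eps>0$, the gap with label $(2,1,0,\dots,0)$ is collapsed for some $v_s$.
\end{thm}

\begin{rem}
The potential $v_s$ in Theorem \ref{collapse} has $\Gamma_k\ne0$ for all $k$ on the axes, and for $k=(2,1,0,\dots,0)$ it has $\Gamma_k\neq0$ for all but one value of $s$. We do not know whether the exceptional set in part 2 of Theorem \ref{main} is always empty. Nor do we prove part 2 for a prescribed $v$ that is neither even nor analytic.
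\end{rem}

\subsection{Previous works}
In dimension one, Cantor spectrum for the almost Mathieu operator was proved by Puig \cite{Pui04} and Avila--Jitomirskaya \cite{AJ09}. For $C^2$ cosine type potentials see \cite{Sin87,WZ17,FV21,GWX25}. For analytic potentials with positive Lyapunov exponent see Goldstein--Schlag \cite{GS11}, Ge--Jitomirskaya--You \cite{GJY26} and Han--Schlag--Yang \cite{HSY26}. These arguments rely on transfer matrices, on simplicity of eigenvalues, or on the eigenvalue separation lemma of Fr\"ohlich--Spencer--Wittwer \cite{FSW90}.

For $d\geq2$, localization for \eqref{model} is known for cosine type potentials \cite{Din97,CSZ23,CSZ24} and for all non-constant analytic potentials \cite{CSZ26}. Much less is known about gaps. The examples with Cantor spectrum of Damanik--Fillman--Gorodetski \cite{DFG19} and Helffer--Liu--Qu--Zhou \cite{HLQZ26} are separable. Kachkovskiy--Parnovski--Shterenberg \cite{KPS26} recently obtained Cantor spectrum on $\Z^d$ for generic monotone potentials.

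If $v=2\cos2\pi\theta$, Aubry duality turns \eqref{model} into a one-dimensional Schr\"odinger operator with a small multi-frequency potential, to which reducibility theory applies \cite{Eli92}. For the corresponding Hill equation, Puig and Sim\'o \cite{PS06} proved that gap edges are analytic in the coupling and used this to open gaps; see also \cite{BPS03}. We borrow from them the principle that analyticity, together with one non-zero Taylor coefficient, opens a gap. For general $v$ the dual operator has several frequencies and long range hopping, and we do not use it. To our knowledge, Theorem \ref{main} is the first Cantor spectrum result for prescribed continuous potentials in \eqref{model}, $d\ge2$, that goes beyond the cosine.

\subsection{New ingredients of the proof}
We use a multi-scale analysis in which resonances are described by the two zeros of the determinant of a Schur complement. This is Bourgain's method \cite{Bou00}, developed on $\Z^d$ in \cite{CSZ26}. Our Morse type hypotheses are modeled on \cite{FSW90,FV21,CSZ24}. We add two ingredients.

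\subsubsection{Tracking the gap label}
By counting negative eigenvalues at each scale, we show that the difference of the two resonant phases equals $\pm\cN(E)$, up to a small error and a controlled element of $\Z^d\cdot\omega+\Z$. Hence, when $\cN(E)=y_k$, only finitely many double resonances occur.

\subsubsection{Continuation of a collapsed gap}
At a fixed phase, resonances obstruct analytic continuation in $\eps$. We continue instead along the curve on which the two resonant phases coincide. On that curve every small divisor is comparable to $\|x\cdot\omega\|^2$, also for complex $\eps$. No parameter has to be excluded, and no lower bound on tunneling is needed.

\subsection{Outline of the proof}
At an energy in $\cG_k$ the induction converges to a finite matrix. The gap is collapsed exactly when this matrix has a two-dimensional kernel. Near a coupling where that happens, we construct a holomorphic $2\times2$ matrix $\fm(\eps)$ whose real zeros are the couplings at which $\cG_k$ collapses. So these couplings form a discrete set or fill the whole interval. At $\eps=0$ an entry of $\fm$ begins with $\Gamma_k\eps^{|k|}$, which excludes the second alternative if $\Gamma_k\neq0$. The labels on one axis already give a dense set of gaps.

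\subsection{Organization of the paper}
Section \ref{pre} contains notation and two general lemmas, which are proved in the Appendix. The induction and the analytic continuation are in Section \ref{msa}. The theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{pre}
For $p=(E,\eps,\sigma)$ put
$$L=L(\theta;p)=\eps\Delta+v(\theta+\sigma+x\cdot\omega)\delta_{x,y}-E .$$
The phase $\theta$ is always real, and primes denote $\theta$-derivatives. The parameter $p$ may be complex, with $\sigma=0$ unless $v$ is analytic. We write $A_S=1_SA1_S$, and we extend operators on subsets of $\Z^d$ by zero. The norm
$$\|A\|_\kappa=\sum_{z\in\Z^d}e^{\kappa|z|}\sup_x|A(x+z,x)|$$
is submultiplicative and dominates the operator norm.

If $L_{S^c}$ is invertible on $\ell^2(S^c)$, let $G^S$ be its inverse and put
$$\Phi^S=1_S-\eps G^S\Delta1_S,\qquad K^S=L_S-\eps^21_S\Delta G^S\Delta1_S .$$
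Thus $K^S$ is the Schur complement of $L$ on $S$. Derivatives are always taken with $S$ fixed.

\begin{lem}[Schur complements]\label{schur}
Suppose that $G^S$ exists.
\begin{itemize}
\item[(1)] $L\Phi^S=K^S$, and $L$ is invertible if $K^S$ is. For $\partial=\partial_\theta,\partial_E$ we have $\partial K^S=(\Phi^S)^T(\partial L)\Phi^S$. In particular $\partial_EK^S\le-1$ on $\ell^2(S)$ for real $p$.
\item[(2)] Let $S=\hat S\sqcup T$ and $K=K^S$. If $K_T$ is invertible on $\ell^2(T)$, then
$$G^{\hat S}=G^S+\Phi^SK_T^{-1}(\Phi^S)^T,\qquad K^{\hat S}=K_{\hat S}-1_{\hat S}KK_T^{-1}K1_{\hat S}.$$
\item[(3)] If $G^{S_1}$ and $G^{S_2}$ exist, then
$$G^{S_1}1_{S_2^c}-1_{S_1^c}G^{S_2}=\eps G^{S_1}\big(\Delta1_{S_1\setminus S_2}-1_{S_2\setminus S_1}\Delta\big)G^{S_2}.$$
\end{itemize}
\end{lem}

A bounded measurable family $A(\theta)$ is \emph{covariant} if $A(\theta+z\cdot\omega)(x,y)=A(\theta)(x+z,y+z)$. A family of sets $S(\theta)$ is covariant if $1_{S(\theta)}$ is. Put $\cT(A)=\int_\T A(\theta)(0,0)\,d\theta$, and for self-adjoint $A$ put $\nu(A)=\cT(1_{(-\infty,0)}(A))$. For real $p$ we have $\nu(L)=\cN(E)$.

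\begin{lem}[Counting negative spectrum]\label{count}
Let $p$ be real and let all sets be covariant.
\begin{itemize}
\item[(1)] $\nu$ is constant along a norm continuous path of self-adjoint covariant families that are boundedly invertible on $\ell^2(S(\theta))$.
\item[(2)] $|\nu(L)-\nu(L_{S^c})|\le\cT(1_S)$.
\item[(3)] In Lemma \ref{schur}(2), if $G^S$ is uniformly bounded, then $\nu(L_{\hat S^c})=\nu(L_{S^c})+\nu(K_T)$.
\end{itemize}
\end{lem}

By (1), an open gap $\cG_k$ stays open under small changes of $\eps$ and small uniform changes of $v$. The number of negative eigenvalues of a real symmetric matrix $M$ is denoted by $\ind M$.

\section{Multi-scale analysis}\label{msa}
In \S\S\ref{hyp}--\ref{station}, $v$ is an arbitrary cosine type potential. We fix a large $\ell_*=\ell_*(v,d,\tau,\gamma)$, which can be chosen locally uniformly in $v\in C^2$. We put $\eps_0=\frac12e^{-\ell_*^4}$ and consider $|\eps|<2\eps_0$ and $E$ within distance $1$ of $v(\T)$.

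\subsection{Induction definitions and hypotheses}\label{hyp}
A \emph{stage} consists of
\begin{itemize}
\item a scale $\ell\ge\ell_*$, a radius $w$ with $e^{-\ell}\le w\le e^{-\ell^{1/10}}$, and a rate $\kappa\in[1,2]$;
\item one or two \emph{cells} $(c_i,P_i)$, where $c_i\in\T$, $P_i\subset\{|x|\le\ell\}$ and $1\le\#P_i\le\sqrt\ell$.
\end{itemize}
We always write $\rho=e^{-\ell^{3/2}}$.

Given $\theta$, a pair $(i,y)$ with $y\in\Z^d$ defines the \emph{block} $P_i+y$. Its \emph{phase} is $\theta+y\cdot\omega$ and its \emph{offset} is $\|\theta+y\cdot\omega-c_i\|$. Let $S(\theta,r)$ be the union of the blocks of offset at most $r$. A set is \emph{admissible} at $\theta$ if it is a union of blocks of offset at most $5w$ that includes all blocks of offset at most $w$.

\begin{hp}\label{h1}
For every $\theta$, blocks of offset at most $5w$ defined by different pairs $(i,y)$ are at distance at least $\ell^4$.
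\end{hp}
\begin{hp}\label{h2}
If $S$ is admissible at $\theta$, then $G^S(\theta)$ exists and $\|G^S(\theta)\|_\kappa\le e^\ell$.
\end{hp}
For a stage with one cell, Hypothesis \ref{h1} follows from the Diophantine condition and $w\le e^{-\ell^{1/10}}$.

The set $S(c_i,3w)$ is admissible at every point of $W_i=[c_i-2w,c_i+2w]$. On $W_i$ we can therefore define the $C^2$ functions
$$M_i(\theta)=\big(K^{S(c_i,3w)}(\theta)\big)_{P_i},\qquad f_i=\det M_i .$$
\begin{hp}\label{h3}
$\|M_i\|,\|M_i'\|,\|M_i''\|\le\ell$ on $W_i$. Consequently $|f_i|,|f_i'|,|f_i''|\le e^\ell$.
\end{hp}
The remaining two hypotheses concern real $p$ only.
\begin{hp}\label{h4}
The stage is of one of the following types.

\emph{Type I.} There are two cells. On $W_i$ we have $|f_i'|\ge e^{-\ell}$, and $f_i$ has a zero $r_i$ with $|r_i-c_i|\le w/4$.

\emph{Type II.} There is one cell, and we drop the index. For some sign $\varsigma$ we have $\varsigma f''\ge e^{-\ell}$ on $W$, and $\varsigma f>0$ for $w/4\le|\theta-c|\le2w$. The function $f$ has a critical point $s$ with $|s-c|\le w/4$.
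\end{hp}
The functions $\ind M_i$ are locally constant off the zeros of $f_i$. At a zero $r$ let $j(r)=\ind M_i(r-)-\ind M_i(r+)$; this is $\pm1$ if the zero is simple. Summing over all zeros in all cells, put
$$\mu=\sum_r j(r)\,r\in\T,\qquad \tilde\cN=\nu\big(L_{S(\theta,w)^c}\big)+\sum_i\int_{c_i-w}^{c_i+w}\ind M_i(\theta)\,d\theta .$$
By Lemma \ref{count}(2),
\begin{equation}\label{approx}
|\tilde\cN-\cN(E)|\le8w\sqrt\ell .
\end{equation}
\begin{hp}\label{h5}
$\sum_rj(r)=0$, and $\tilde\cN\equiv\mu+m\cdot\omega \pmod 1$ for some $m\in\Z^d$ with $|m|\le\ell$.
\end{hp}
In Type I this gives $\mu=\pm(r_1-r_2)$. In Type II it gives $\ind M(c-w)=\ind M(c+w)$.

\begin{rem}\label{slack}
The stages constructed below satisfy the bounds for $G^S$ and $M_i$ in Hypotheses \ref{h2} and \ref{h3} with the right sides halved. By a Neumann series, both hypotheses then persist when $p$ moves by at most $e^{-10\ell}$ in the complex domain. There $M_i,M_i',M_i''$ are holomorphic in $p$, and their first and second $p$-derivatives are bounded by $e^{C\ell}$. To vary $\sigma$ we also need $\ell$ to be large in terms of the complex extension of $v$. We do this only at arbitrarily late stages, so $\eps_0$ is not affected.
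\end{rem}

\subsection{Green's function estimates}
In this subsection $p$ may be complex. Fix $\theta$ and put $S=S(\theta,w)$. For a union $T$ of blocks of $S$, let $\mathbf M_T$ be the direct sum of the matrices $M_i(\theta+y\cdot\omega)$ over its blocks $P_i+y$.

\begin{lem}\label{dec}
Under Hypotheses \ref{h1} and \ref{h2}, $K^S=\mathbf M_S+R$ with
$$\|\partial_\theta^aR\|_{\kappa-1/\ell}\le e^{-\ell^3/2},\qquad a=0,1,2.$$
\end{lem}
\begin{proof}
Since $G'=-GL'G$, the $\kappa$-norms of $G^S$, $K^S$ and their first two derivatives are at most $e^{C\ell}$. Entries of $K^S$ between different blocks have range at least $\ell^4$. Their contribution to the $(\kappa-1/\ell)$-norm is therefore at most $e^{C\ell-\ell^3}$.

For a diagonal block, translate so that $y=0$. Then $S$ and $S(c_i,3w)$ are both admissible and contain $P_i$, so their symmetric difference is at distance at least $\ell^4$ from $P_i$. By Lemma \ref{schur}(3), the entries of the two Green's functions between neighbors of $P_i$ differ by at most $e^{C\ell-\ell^4}$, and so do their derivatives. A block has diameter at most $2\ell$, so passing to the weighted norm costs only another factor $e^{C\ell}$.
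\end{proof}

\begin{lem}\label{step}
Assume Hypotheses \ref{h1}--\ref{h3}. Let $S=\hat S\sqcup T$ be a partition into unions of blocks, and suppose that $|f_i(\theta+y\cdot\omega)|\ge\rho^2$ for each block $P_i+y$ of $T$. Then
$$\|G^{\hat S}\|_{\kappa-1/\ell}\le\rho^{-3},\qquad \|\partial_\theta^a(K^{\hat S}-\mathbf M_{\hat S})\|\le e^{-\ell^3/3}\quad(a=0,1,2).$$
Moreover, the segment from $\mathbf M_T$ to $(K^S)_T$ consists of operators with uniformly bounded inverses.
\end{lem}
\begin{proof}
On a block of $T$ we have $\|M_i^{-1}\|\le\ell^{\sqrt\ell}\rho^{-2}$. Hence $\|\mathbf M_T^{-1}\|_\kappa\le e^{C\ell}\rho^{-2}$. By Lemma \ref{dec} and a Neumann series, $\mathbf M_T+tR_T$ has an inverse of $(\kappa-1/\ell)$-norm at most $\rho^{-5/2}$ for $0\le t\le1$. The first two derivatives of $(K^S)_T^{-1}$ are then bounded by $\rho^{-9}$. Now apply Lemma \ref{schur}(2), noting that $1_{\hat S}K^S1_T=1_{\hat S}R1_T$.
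\end{proof}

\subsection{Construction of the next length scale}\label{next}
Let $p$ be real, and consider a stage satisfying Hypotheses \ref{h1}--\ref{h5}. We mark the objects of the next stage with a hat and put $\hat\kappa=\kappa-1/\ell$. The scales will at least square at each step, so the rates stay in $[1,2]$ if we start with $\kappa=2$. There are four cases. In each we also name a matrix $M^\circ$ which will approximate the new matrices $\hat M$.

\begin{itemize}
\item[(a)] \emph{Type I, and $\|r_1+l\cdot\omega-r_2\|>10\rho$ for all $|l|\le2\ell^8$.} Take the cells $(r_i,P_i)$, with $\hat w=\rho$ and $\hat\ell=\ell^2$. Put $M^\circ=M_i$.
\item[(b)] \emph{Type I, and $\|r_1+l\cdot\omega-r_2\|\le10\rho$ for some $|l|\le2\ell^8$.} Take the single cell $(\hat c,P_1\cup(P_2+l))$, where $\hat c$ is the midpoint of $r_1$ and $r_2-l\cdot\omega$, with $\hat w=\sqrt\rho$ and $\hat\ell=\ell^{10}$. Put $M^\circ(\theta)=M_1(\theta)\oplus M_2(\theta+l\cdot\omega)$.
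\item[(c)] \emph{Type II, and $\varsigma f(s)\le-\rho^{3/2}$.} Then $f$ has two zeros $r_1<s<r_2$ within $w/4$ of $c$. Take the cells $(r_i,P)$, with $\hat w=\rho$ and $\hat\ell=\ell^2$. Put $M^\circ=M$.
\item[(d)] \emph{Type II, and $\varsigma f(s)>-\rho^{3/2}$.} Take the cell $(s,P)$, with $\hat w=\sqrt\rho$ and $\hat\ell=\ell^2$. Put $M^\circ=M$.
\end{itemize}

\begin{prop}\label{ind}
The new stage satisfies Hypotheses \ref{h1}--\ref{h5}. It is of Type I in cases (a), (c) and of Type II in cases (b), (d). With $f^\circ=\det M^\circ$, on each new interval $\hat W$ we have
\begin{equation}\label{close}
\|\hat M-M^\circ\|_{C^2}\le e^{-\ell^3/3},\qquad\|\hat f-f^\circ\|_{C^2}\le e^{-\ell^3/4}.
\end{equation}
\end{prop}
\begin{proof}
In case (c), the bound $|f''|\le e^\ell$ gives
\begin{equation}\label{apart}
|r_i-s|\ge e^{-\ell/2}\rho^{3/4}.
\end{equation}

\emph{Hypothesis \ref{h1}.} Only blocks from different cells need attention. In case (a) their positions differ by more than $2\ell^8$, so their distance is at least $\ell^8=\hat\ell^4$. In case (c) their positions $y_1,y_2$ are different by \eqref{apart}, and $\|(y_1-y_2)\cdot\omega\|\le w$. The Diophantine condition then gives $|y_1-y_2|>2\ell^8$.

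\emph{Hypotheses \ref{h2} and \ref{h3}.} Let $\hat S$ be admissible at $\theta$ for the new stage. It is a union of old blocks of offset at most $w$. We claim that $|f_i|\ge\rho^2$ at the phase $\phi$ of every other block of $S(\theta,w)$.

In cases (a) and (b) we have $|\phi-r_i|\ge\hat w/2$, so $|f_i(\phi)|\ge e^{-\ell}\hat w/2$. In case (c) both $|\phi-r_i|$ are at least $\rho$, and
$$|f(\phi)|\ge\tfrac12e^{-\ell}|\phi-r_1||\phi-r_2|\ge\rho^2$$
by \eqref{apart}. In case (d),
\begin{equation}\label{cased}
\varsigma f(\phi)\ge\tfrac12e^{-\ell}|\phi-s|^2-\rho^{3/2}\ge\rho^2\qquad\text{if }|\phi-s|\ge\hat w/4 .
\end{equation}
This proves the claim. Lemma \ref{step} now gives \eqref{close} and both hypotheses, since $\rho^{-3}\le e^{\hat\ell}/2$ and $\ell+1\le\hat\ell/2$.

\emph{Hypothesis \ref{h4}.} In cases (a) and (c), $f^\circ$ vanishes at the new center, and $|(f^\circ)'|\ge\rho$ on $\hat W$. In case (c) this uses \eqref{apart}.

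In case (b), $f^\circ$ is the product of two functions that are at most $3e^\ell\sqrt\rho$ on $\hat W$ and have derivatives of size at least $e^{-\ell}$. So $\varsigma(f^\circ)''\ge e^{-2\ell}$ for some sign $\varsigma$. The two zeros of $f^\circ$, counted with multiplicity, lie within $5\rho$ of $\hat c$, and hence so does its critical point. It follows that $\varsigma f^\circ\ge\rho^2$ for $|\theta-\hat c|\ge\hat w/4$. In case (d) the same inequality is \eqref{cased}.

In all cases \eqref{close} transfers these properties to $\hat f$, with the lower bound $e^{-\hat\ell}$.

\emph{Hypothesis \ref{h5}.} Let $T=S(\theta,w)\setminus\hat S(\theta,\hat w)$. Lemmas \ref{count} and \ref{step} give
\begin{equation}\label{inertia}
\nu\big(L_{\hat S(\theta,\hat w)^c}\big)=\nu\big(L_{S(\theta,w)^c}\big)+\nu(\mathbf M_T).
\end{equation}
By covariance, $\nu(\mathbf M_T)$ is the sum over $i$ of the integral of $\ind M_i$ over the phases of the blocks of $T$. Hence the new value of $\tilde\cN$ minus the old one is
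\begin{equation}\label{diff}
\sum_{\text{new cells}}\int_{\hat c-\hat w}^{\hat c+\hat w}\big(\ind\hat M-\ind M^\circ\big)\,d\theta .
\end{equation}
At the endpoints $|f^\circ|\ge\rho^2$, so the integrand vanishes there by \eqref{close}. All old zeros lie in the new intervals, after a shift of $r_2$ by $-l\cdot\omega$ in case (b). Thus the sum of the jumps remains zero. Integration by parts shows that \eqref{diff} equals $\hat\mu-\mu^\circ$ modulo $1$, where $\mu^\circ$ is formed from the jumps of $\ind M^\circ$. Finally, $\mu^\circ=\mu\pm l\cdot\omega$ in case (b), and $\mu^\circ=\mu$ otherwise.
\end{proof}

\subsection{The initial scale}
Take $\ell=\ell_*$, $\sigma=0$, $P_i=\{0\}$ and $M_i=v-E$.

If $\min v+\rho^{3/2}<E<\max v-\rho^{3/2}$, let $r_1,r_2$ be the zeros of $v-E$ and apply rule (a) or (b). Since $v$ is of cosine type, there is $c_v>0$ with
$$\|r_1-r_2\|\ge c_v\rho^{3/4},\quad|v'(r_i)|\ge c_v\|r_1-r_2\|,\quad|v(\theta)-E|\ge c_v\|\theta-r_1\|\,\|\theta-r_2\|.$$
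In case (b) this forces $l\neq0$, and then $|v'(r_i)|\ge2e^{-\ell}$ by the Diophantine condition. For the remaining $E$ apply rule (d), with $s$ the critical point whose value is closer to $E$.

In every case $|v(\theta+x\cdot\omega)-E|\ge\rho^2$ outside any admissible set, and $f^\circ$ has the properties listed in the proof of Proposition \ref{ind}. As $|\eps|\le e^{-\ell^4}$, a Neumann series gives Hypothesis \ref{h2} with $\hat\kappa=2$, as well as \eqref{close}. Hypotheses \ref{h1}, \ref{h3} and \ref{h4} follow as before.

By Lemma \ref{count}(1), the first term of $\tilde\cN$ has the same value as at $\eps=0$. So $\tilde\cN$ is the length of the arc $\{v<E\}$ plus the expression \eqref{diff}. Modulo $1$, that length is the signed sum of the zeros of $v-E$. This gives Hypothesis \ref{h5}.

We have now constructed, for each real $(E,\eps)$, an infinite sequence of stages. We index it by $n$ and write $\ell_n,w_n,\rho_n$, and so on.

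\begin{lem}\label{sym}
If $v$ is even, then for every stage of Type II there is $h\in\Z^d$ such that
$$2c+h\cdot\omega\in\Z,\qquad P=h-P,\qquad s=c.$$
Moreover $M(2c-\theta)=\mathsf RM(\theta)\mathsf R$, where $\mathsf R$ is induced by $x\mapsto h-x$.
\end{lem}
\begin{proof}
Call $(-c-h\cdot\omega,h-P)$ a mirror image of the cell $(c,P)$. We show by induction that in Type I the two cells are mirror images of each other, and that in Type II the cell is its own mirror image.

If this holds, then the family of blocks and their offsets, like $L$, is invariant under $(\theta,x)\mapsto(-\theta,-x)$. So the matrices $M_i$ and their zeros and critical points are symmetric too. Rules (a), (c), (d) then preserve the property with the same $h$. Rule (b) preserves it with $h+l$ in place of $h$. For the initial scale, note that $v-E$ is even.
\end{proof}

\subsection{Energies with a gap label}\label{station}
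Let $p$ be real. A sequence of one-cell stages is called \emph{stationary} if the following holds. The stages have a common set $P$ and satisfy Hypotheses \ref{h1}--\ref{h3}, with Remark \ref{slack} applicable for large $n$. We have $\ell_{n+1}=\ell_n^2$ and $W_{n+1}\subset W_n$, and there is a point $c$ with $|c-c_n|\le w_n/2$ for all $n$. Finally, for some sign $\varsigma$ and some $a>0$,
\begin{equation}\label{stat}
\|M_{n+1}-M_n\|_{C^2(W_{n+1})}\le e^{-\ell_n^3/3},\qquad
\varsigma f_n''\ge a,\quad\varsigma f_n\ge-e^{-\ell_n^3/5}\ \text{ on }W_n .
\end{equation}
We then put $M_\infty=\lim M_n(c)$ and $M_\infty'=\lim M_n'(c)$.

\begin{lem}\label{label}
If $E\in\cG_k$, the sequence constructed above is stationary from some index on.
\end{lem}
\begin{proof}
By \eqref{diff}, and by \eqref{approx} at the next stage, we have $|\tilde\cN-\cN(E)|\le12\hat w\hat\ell^{1/2}\le w$ at every stage. Suppose that a stage with $\ell\ge|k|$ is of Type I. Hypothesis \ref{h5} and $\cN(E)=y_k$ give $\|c_1+l\cdot\omega-c_2\|\le2w$ for some $|l|\le2\ell$. At $\theta=c_1$ the blocks $P_1$ and $P_2+l$ then violate Hypothesis \ref{h1}.

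So only rule (d) is used from some index on. The centers converge, and \eqref{close} gives the first two estimates in \eqref{stat}. For the third, note that $s_n\in W_{n+1}$. Therefore
$$\min_{W_n}\varsigma f_n=\varsigma f_n(s_n)\ge\varsigma f_{n+1}(s_{n+1})-e^{-\ell_n^3/4}\ge-\rho_{n+1}^{3/2}-e^{-\ell_n^3/4},$$
and $\rho_{n+1}=e^{-\ell_n^3}$.
\end{proof}

\begin{lem}\label{kernel}
For a stationary sequence, $Q=\ker M_\infty$ has dimension at most two.
\begin{itemize}
\item[(1)] If $\dim Q\le1$, then $\Sigma$ misses an open interval having $E$ as an endpoint.
\item[(2)] If $\dim Q=2$, then the bilinear form $A$ defined by $M_\infty'$ on $Q$ is non-degenerate, and $\Sigma$ accumulates at $E$ from both sides.
\end{itemize}
\end{lem}
\begin{proof}
The limit of $f_n''(c)$ is non-zero by \eqref{stat}. It would vanish if $\dim Q\ge3$. If $\dim Q=2$, it equals $2\det A\cdot\det(M_\infty|_{Q^\perp})$, so $A$ is non-degenerate.

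(1) The matrices $M_n(\theta)$ converge to $M_\infty$ uniformly for $\theta\in W_n$. Hence, for large $n$, all their eigenvalues except possibly one, $\lambda_n(\theta)$, stay a fixed distance from $0$ and have fixed signs. By \eqref{stat}, either $\lambda_n\ge-Ce^{-\ell_n^3/5}$ for all large $n$, or $\lambda_n\le Ce^{-\ell_n^3/5}$ for all large $n$. Assume the former; in the other case we raise $E$ instead of lowering it.

Let $e^{-\ell_n^{5/2}}\le\eta\le e^{-\ell_n^{5/4}}$, and replace $E$ by $E-\eta$. By Lemma \ref{schur}(1) and Remark \ref{slack}, each eigenvalue of $M_n(\theta)$ increases by an amount between $\eta$ and $e^{C\ell_n}\eta$. So none of them lies in $(-\eta/2,\eta/2)$. By Lemma \ref{dec}, $K^{S(\theta,w_n)}$ is invertible, and thus $E-\eta\notin\Sigma$. Since $\ell_{n+1}=\ell_n^2$, these ranges of $\eta$ cover an interval $(0,\eta_0)$.

(2) Choose $u\in Q$ with $g=A(u,u)\ne0$. At the phase $c$ put $\varphi=\Phi^{S(c,w_n)}u$. Lemmas \ref{schur}(1) and \ref{dec} give, as $n\to\infty$,
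$$\|\varphi\|\le Ce^{\ell_n},\qquad\|L(c)\varphi\|\le e^{-\ell_n^3/4},\qquad\langle\varphi,L'(c)\varphi\rangle\to g .$$
For $\eta=\pm e^{-\ell_n^2}$ and $B=L(c+\eta)$ it follows that
$$\langle\varphi,B\varphi\rangle=\eta(g+o(1)),\qquad\|B\varphi\|^2\le e^{C\ell_n}\eta^2=o(|\eta|).$$
The spectrum of $B$ is $\Sigma-E$. If $\Sigma$ missed $(E,E+r)$, then $B\le B^2/r$, which is impossible when $\eta g>0$. The other side is excluded by taking $\eta g<0$.
\end{proof}

\subsection{Analytic continuation of a collapsed gap}
\begin{prop}\label{key}
Let $v$ be even or real analytic. Suppose that $\cG_k$ is collapsed at a real coupling $\eps_*$ with $|\eps_*|<2\eps_0$. There are a complex disc $D$ centered at $\eps_*$ and a holomorphic $2\times2$ matrix $\fm(\eps)$ on $D$ such that, for real $\eps\in D$,
$$\cG_k\text{ is collapsed at }\eps\iff\fm(\eps)=0 .$$
If $\eps_*=0$, then in a suitable basis the off-diagonal entry of $\fm$ is $\Gamma_k\eps^{|k|}+O(\eps^{|k|+1})$.
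\end{prop}
\begin{proof}
Let $\cG_k=\{E_*\}$ and $p_*=(E_*,\eps_*,0)$. By Lemma \ref{label} the stages for $p_*$ are eventually stationary. Let $c,P,\varsigma,M_\infty,Q,A$ be the associated objects. Since the gap is collapsed, Lemma \ref{kernel} gives $\dim Q=2$.

The form $A$ is indefinite. Indeed, if $|\eta|$ is comparable to $w_n$, the two small eigenvalues of $M_n(c+\eta)$ are $\eta$ times those of $A$, up to $o(\eta)$. If $A$ were definite, $\ind M_n$ would differ by two at the points $c_n\pm w_n$, contrary to Hypothesis \ref{h5}.

We can therefore choose a real basis $e_1,e_2$ of $Q$ with
$$A(e_1,e_1)=A(e_2,e_2)=0,\qquad A(e_1,e_2)\ne0.$$
If $v$ is even, the reflection $\mathsf R$ of Lemma \ref{sym} commutes with $M_\infty$ and anticommutes with $M_\infty'$. As $A$ is non-degenerate, we can then take $e_1$ even and $e_2$ odd.

\smallskip
\emph{Step 1: equations for a double zero.} Let $M(\theta)$ be a complex symmetric matrix function with $M(c),M'(c)$ close to $M_\infty,M_\infty'$. Let $\fm(\theta)$ be its Schur complement on $Q$, regarded as a bilinear form. Then $\fm'(c)$ is close to $A$. So there is a unique $u=e_1+\alpha e_2$ with $\alpha$ small and $\fm'(c)(u,u)=0$, and it depends holomorphically on $M(c),M'(c)$. Put
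$$F=\big(\fm(c)(u,e_1),\ \fm(c)(u,e_2)\big).$$
If $F=0$, then $\fm(c)$ is singular and its adjugate is a multiple of $uu^T$. Hence
\begin{equation}\label{double}
F=0\ \Longrightarrow\ \det M(c)=(\det M)'(c)=0 .
\end{equation}

If $v$ is analytic, we shall solve $F=0$ for $z=(E,\sigma)$. If $v$ is even, we keep $\sigma=0$. All matrices below then have the symmetry of Lemma \ref{sym}, so $u=e_1$ and the second component of $F$ vanishes identically. In that case we discard this component and solve for $z=E$. In both cases we write $p=(z,\eps)$ and $p_*=(z_*,\eps_*)$.

\smallskip
\emph{Step 2: solution on a fixed disc.} Fix an index $N$ so large that all constants depending on $M_\infty$ and $M_\infty'$ are less than $\ell_N$. Keep stage $N$ and discard the later stages. For $n>N$ use instead the cell $(c,P)$, with $\ell_n=\ell_{n-1}^2$, $w_n=\sqrt{\rho_{n-1}}$, and the same rates as before. Put
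$$\delta_n=e^{-\ell_n^{5/4}},\qquad D=\{|\eps-\eps_*|<\delta_N^2\},\qquad z_{N-1}(\eps)\equiv z_* .$$
We construct holomorphic maps $z_n$ on $D$, $n\ge N$, and domains
$$\Omega_n=\{(z,\eps):\ \eps\in D,\ |z-z_{n-1}(\eps)|<\delta_n\}.$$
Denote by $\fm_n,F_n$ the objects of Step 1 formed from $M_n$. We require:
\begin{itemize}
\item[(i)] stage $n$ satisfies Hypotheses \ref{h1}--\ref{h3} for all $p\in\Omega_n$;
\item[(ii)] if $n>N$, then $\|M_n-M_{n-1}\|_{C^2(W_n)}\le e^{-\ell_{n-1}^3/3}$ on $\Omega_n$;
\item[(iii)] $F_n(z_n(\eps),\eps)=0$ and $|z_n-z_{n-1}|\le\delta_n/4$;
\item[(iv)] if $n>N$, then $|z_n-z_{n-1}|\le e^{-\ell_{n-1}^3/4}$.
\end{itemize}
By (iii) the domains are nested. The sets removed in the definition of $M_n$ do not depend on $p$. So $M_n$ and $F_n$ are holomorphic on $\Omega_n$.

For $n=N$, (i) is Remark \ref{slack}. At $p_*$ the quantities $\fm_N(c)$, $\fm_N'(c)-A$ and $\alpha$ are $O(e^{-\ell_N^3/4})$. Also $\partial_E\fm_N\le-1$, as in Lemma \ref{schur}(1), and $\partial_\sigma\fm_N=\fm_N'$. Thus in the analytic case the Jacobian $J=\partial_zF_N(p_*)$ is, up to $O(e^{-\ell_N^3/5})$,
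$$\begin{pmatrix}\partial_E\fm_N(e_1,e_1)&0\\ \partial_E\fm_N(e_1,e_2)&A(e_1,e_2)\end{pmatrix}.$$
In the even case it is the upper left entry. In both cases $\|J^{-1}\|\le e^{C\ell_N}$. Remark \ref{slack} gives, on $\Omega_N$,
$$\|\partial_zF_N-J\|\le e^{C\ell_N}\delta_N,\qquad|F_N(z_*,\eps)|\le e^{C\ell_N}\delta_N^2 .$$
So $z\mapsto z-J^{-1}F_N(z,\eps)$ is a contraction of the ball $|z-z_*|\le\delta_N/2$. Its fixed point $z_N(\eps)$ is holomorphic and satisfies (iii).

Suppose that $z_n$ has been constructed. By Hypothesis \ref{h4} at $p_*$, Remark \ref{slack} and (ii), we have $\varsigma\operatorname{Re}f_n''\ge\frac12e^{-\ell_N}$ on $W_n\times\Omega_n$. Together with \eqref{double} this gives the main estimate
\begin{equation}\label{quad}
\varsigma\operatorname{Re}f_n(\theta;z_n(\eps),\eps)\ge\tfrac14e^{-\ell_N}|\theta-c|^2\qquad(\theta\in W_n,\ \eps\in D).
\end{equation}
Moving $z$ by $\delta_{n+1}=e^{-\ell_n^{5/2}}$ changes $f_n$ by at most $e^{C\ell_n}\delta_{n+1}$. Hence $|f_n|\ge\rho_n^2$ for $p\in\Omega_{n+1}$ and $|\theta-c|\ge w_{n+1}$. Lemma \ref{step} now gives (i) and (ii) for $n+1$.

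By (ii) and Cauchy's estimate, $F_{n+1}-F_n$ and its $z$-derivative are $O(e^{-0.3\ell_n^3})$ on the ball $|z-z_n(\eps)|\le\delta_{n+1}/2$. Summing these errors over the stages, we get $\|1-J^{-1}\partial_zF_{n+1}\|\le\frac12$ on that ball. So $z\mapsto z-J^{-1}F_{n+1}(z,\eps)$ is a contraction of it, and the fixed point $z_{n+1}(\eps)$ satisfies (iii) and (iv). This completes the induction.

The limit $z(\eps)=\lim z_n(\eps)$ is holomorphic on $D$, and $p(\eps)=(z(\eps),\eps)$ lies in every $\Omega_n$. Define
$$\fm(\eps)=\lim_{n\to\infty}\fm_n(c;p(\eps)).$$
The convergence is uniform, so $\fm$ is holomorphic. It is singular, because $F_n(p(\eps))\to0$.

\smallskip
\emph{Step 3: real couplings.} Let $\eps\in D$ be real. Then $p(\eps)$ is real, by uniqueness of the fixed points. By (ii), (iv) and \eqref{quad}, the stages of Step 2 form a stationary sequence at $p(\eps)$. Its limit matrix has a kernel of dimension two if $\fm(\eps)=0$, and of dimension one otherwise. By Lemma \ref{kernel}, it only remains to show that the energy $E(\eps)$ of $p(\eps)$ belongs to $\cG_k$.

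For a one-cell stage put
$$I_n=\nu\big(L_{S(\theta,w_n)^c}\big)+2w_n\ind M_n(c_n+w_n).$$
For real $p\in\Omega_N$, the operators $L_{S(\theta,w_N)^c}$ are invertible. So are the matrices $M_N(c_N\pm w_N)$, since their determinants are at least $e^{-4\ell_N}$ in modulus at $p_*$ and vary by at most $e^{C\ell_N}\delta_N$. Hence $I_N$ does not depend on real $p\in\Omega_N$, and $\ind M_N$ has the same value at the two points $c_N\pm w_N$.

At $p(\eps)$, the function $f_n$ has no zero for $\theta\in W_n$ with $|\theta-c|\ge w_{n+1}$. At $\theta=c\pm w_{n+1}$ we have $\ind M_{n+1}=\ind M_n$. So \eqref{inertia} gives $I_{n+1}=I_n$. By Lemma \ref{count}(2), $I_n$ tends to the IDS, which therefore equals $I_N$ at $p(\eps)$. The same argument applied to the original stages shows that $I_N$ is the IDS at $p_*$, namely $y_k$. A real shift $\sigma$ does not change the IDS. Thus $E(\eps)\in\cG_k$.

\smallskip
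\emph{Step 4: expansion at $\eps_*=0$.} Now $E_*=E_k$, and at $\eps=0$ every $M_n$ is the diagonal matrix with entries $v(\theta+\sigma+x\cdot\omega)-E$, $x\in P$. So $z(0)=z_*$, and $Q$ is spanned by $\delta_{x_-}$ and $\delta_{x_+}$, where
$$c+x_-\cdot\omega=\theta_k,\qquad c+x_+\cdot\omega=\theta_k+y_k\qquad\text{in }\T.$$
In particular $x_+-x_-=k$.

The matrix $\fm_n(c;p(\eps))$ is the Schur complement on $\{x_-,x_+\}$ of $L$ restricted to $P\cup S(c_n,3w_n)^c$. At $\eps=0$ the operator on the other sites is diagonal and boundedly invertible. For fixed $n$ and small $\eps$ we can therefore expand in $\eps\Delta$. The $(x_+,x_-)$ entry becomes a sum over paths from $x_-$ to $x_+$, in which a path of length $j$ carries the factor $\eps^j$. The shortest paths have length $|k|\le2\ell_n$, so they avoid the deleted blocks by Hypothesis \ref{h1}. The entry is thus $\Gamma_k\eps^{|k|}+O(\eps^{|k|+1})$ for every $n$. Taylor coefficients pass to the uniform limit $\fm$.
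\end{proof}

\begin{rem}\label{param}
Let $v_s$ be a segment of even cosine type potentials. Then $L$ is also holomorphic in $s$, and the proof applies with $(\eps,s)$ in place of $\eps$ and a bidisc in place of $D$. If $\eps_*=0$, evenness shows that the sites $x_\pm$ do not depend on $s$. Step 4 then gives the entry $\Gamma_k(v_s)\eps^{|k|}+O(\eps^{|k|+1})$. Moreover, $\fm$ is symmetric and annihilates $e_1=\delta_{x_-}+\delta_{x_+}$. So $\fm$ vanishes as soon as its off-diagonal entry does.
\end{rem}

\section{Proof of the main theorems}\label{proofs}
\subsection{Opening of gaps}
Let $Z_k$ be the set of $\eps\in(-2\eps_0,2\eps_0)$ at which $\cG_k$ is collapsed. It is relatively closed, because open gaps are stable. By Proposition \ref{key}, each point of $Z_k$ is either isolated or interior. Hence the interior of $Z_k$ is both open and closed in $(-2\eps_0,2\eps_0)$.

We have $0\in Z_k$. If $\Gamma_k\ne0$, then $0$ is isolated, again by Proposition \ref{key}. So the interior of $Z_k$ is empty, and $Z_k$ is closed and discrete. It has finitely many points in $[0,\eps_0]$, which proves part 1 of Theorem \ref{main}.

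\subsection{Cantor spectrum}\label{cantor}
Let $k_j=(j,0,\dots,0)$ for $j\ge1$. Since $\Gamma_{k_j}\ne0$, all the gaps $\cG_{k_j}$ are open for $\eps$ outside a countable set. Fix such an $\eps$, and suppose that $\Sigma$ contains an open interval. On this interval $\cN$ is continuous and strictly increasing. As the numbers $y_{k_j}$ are dense in $(0,1)$, it takes one of these values there. The corresponding gap is then a point, a contradiction.

Thus $\Sigma$ is nowhere dense. It is compact, and it has no isolated points because $\cN$ is continuous. This proves part 2.

\subsection{All gaps}
Let $v$ be analytic. For part 3 it suffices to show that $\Gamma_k\ne0$ for each $k\neq0$ and almost every $\omega$. Fix a slab $l<k\cdot\omega<l+1$ with $l\in\Z$. The point $\theta_k$ solves $v(\theta)=v(\theta+y_k)$, and $v'$ has opposite signs at the two ends of the arc. By the implicit function theorem, $\theta_k$ and $E_k$ are real analytic in $\omega$ on the slab. So $\Gamma_k$ is a quotient of real analytic functions there.

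The slab contains a point $\omega=t(\operatorname{sgn}k_1,\dots,\operatorname{sgn}k_d)$ with $t$ irrational. At that point $x^j\cdot\omega=jt$ on every shortest path from $0$ to $k$. All terms of \eqref{Gamma} are then finite, non-zero and equal, so $\Gamma_k\ne0$. The slab is connected, so the zeros of $\Gamma_k$ in it form a null set. This completes the proof of Theorem \ref{main}. \qed

\subsection{Generic $C^2$ potentials}
Choose $U$ so that it consists of cosine type potentials with a common threshold $\eps_0$, and fix $0<\eps<\eps_0$. The set $U_j$ of $v\in U$ for which $\cG_{k_j}$ is open is an open set.

Let $v\in U$ be a trigonometric polynomial. We have $\eps\Delta+v/\lambda=\lambda^{-1}(\lambda\eps\Delta+v)$. So part 1 of Theorem \ref{main} gives $v/\lambda\in U_j$ for all $\lambda\ne1$ close to $1$. Hence $U_j$ is dense in $U$. By \S\ref{cantor}, the spectrum is a Cantor set for every $v\in\bigcap_jU_j$. This proves Theorem \ref{generic}. \qed

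\subsection{Collapsed gaps}
Write $\omega_1=\alpha$, $\omega_2=-\beta$ and $k=(2,1,0,\dots,0)$. Let $v$ be even, of cosine type, and increasing on $[0,\frac12]$. Then $\theta_k=-\alpha+\beta/2$ and $E_k=v(\alpha-\beta/2)$. The numbers
$$X=E_k-v(\beta/2),\qquad Y=v(\alpha+\beta/2)-E_k$$
are positive. The three shortest paths from $0$ to $k$ give
$$\Gamma_k=\frac1{X^2}-\frac2{XY}=\frac{Y-2X}{X^2Y}.$$
For large $\lambda$ we have $Y<2X$ for $v_0=-e^{\lambda\cos2\pi\theta}$, and $Y>2X$ for $v_1=e^{-\lambda\cos2\pi\theta}$. Each $v_s=(1-s)v_0+sv_1$ is a function of $-\cos2\pi\theta$ with positive derivative, and so is of cosine type. The quantity $Y-2X$ is affine in $s$, so $\Gamma_k(v_s)$ changes sign at a single point $s_*\in(0,1)$.

Apply Remark \ref{param} at $(\eps,s)=(0,s_*)$, and fix $s_1<s_*<s_2$ close to $s_*$. For every small $\eps>0$ the off-diagonal entry of $\fm(\eps,s)$ is real and has opposite signs at $s_1$ and $s_2$. It therefore vanishes at some $s$ in between. There $\fm=0$, and $\cG_k$ is collapsed. This proves Theorem \ref{collapse}. \qed

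\appendix
\section{Proof of Lemma \ref{schur}}
The identity $L\Phi^S=K^S$, the invertibility criterion and part (2) are block Gaussian elimination. We have $K^S=(\Phi^S)^TL\Phi^S$. Here $\partial\Phi^S$ has range in $\ell^2(S^c)$, while $L\Phi^S$ has range in $\ell^2(S)$. This gives the formula for $\partial K^S$. For (3), evaluate $G^{S_1}LG^{S_2}$ in two ways, using
$$LG^{S_2}=1_{S_2^c}+\eps1_{S_2}\Delta G^{S_2},\qquad G^{S_1}L=1_{S_1^c}+\eps G^{S_1}\Delta1_{S_1}. \qed$$

\section{Proof of Lemma \ref{count}}
The covariant families form a von Neumann algebra with faithful normal tracial state $\cT$. Projections at distance less than one are equivalent, which gives (1).

For projections we have $\cT(\Pi_1\wedge\Pi_2)\ge\cT(\Pi_1)+\cT(\Pi_2)-1$. If a self-adjoint element $B$ is negative definite on the range of $\Pi$, then $\Pi\wedge1_{[0,\infty)}(B)=0$, and so $\cT(\Pi)\le\nu(B)$. Thus $\nu(B)$ is the largest trace of such a projection. Intersecting with $\ell^2(S^c)$ gives (2).

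An invertible element maps the range of a projection onto the range of an equivalent projection. So $\nu$ is invariant under congruence. Part (3) follows, since Gaussian elimination makes $L_{\hat S^c}$ congruent to $L_{S^c}\oplus K_T$. \qed

\end{document}
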